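\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}

\title{Hecke operators and rational points on a family of cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11F67, 14G05}

\begin{document}

\begin{abstract}
We study binary quadratic forms of discriminant $4\Delta u^2$ whose middle coefficient satisfies a linear congruence to a large modulus, on average over $u$ in a sparse set. We deduce Manin's conjecture, with Peyre's constant, for a family of non-split cubic surfaces over $\Q$ of singularity type $2\mathbf{A}_2$. This family is Zariski dense in the one-dimensional moduli space of cubic surfaces of that type.
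\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix integers $\lambda$ and $\Delta$, with $\Delta$ not a square. This paper is concerned with the rational points of bounded height on the cubic surface $V\subset\mathbb{P}^3$ with equation
\[
x_0x_1x_2=(x_3-\lambda x_0)(x_3^2-\Delta x_0^2).
\]
Its singular points are $(0:1:0:0)$ and $(0:0:1:0)$, both of type $\mathbf{A}_2$. Over $\overline{\Q}$ it has seven lines, namely $x_0=x_3=0$ and $x_i=x_3-\nu x_0=0$ for $i\in\{1,2\}$ and $\nu\in\{\lambda,\pm\sqrt{\Delta}\}$. Their complement $U$ is given by $x_0x_1x_2\neq0$. For a point with coprime integer coordinates we put $H(x)=\max_i|x_i|$, and we consider
\[
N_{U,H}(B)=\#\{x\in U(\Q):H(x)\leq B\}.
\]
The minimal desingularization $\widetilde V$ has Picard rank $6$ over $\Q$. The conjecture of Manin \cite{FMT} thus predicts that $N_{U,H}(B)\sim c_{V,H}B(\log B)^5$, and Peyre \cite{Pe} has proposed a value for $c_{V,H}$.

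Table 1 lists the singularity types for which we know of a published proof of the conjecture for some cubic surface with $\mathbf{ADE}$ singularities. For Cayley's cubic, of type $4\mathbf{A}_1$, the order of magnitude was found by Heath-Brown \cite{HB}; see also the recent preprint \cite{Zh}. Each of these types comprises only finitely many surfaces over $\overline{\Q}$, whereas the type $2\mathbf{A}_2$ has one modulus \cite{BW}. For $V$, this modulus is a non-constant function of $\lambda^2/\Delta$.

\begin{center}
\medskip
\begin{tabular}{|c|c|c|}
\hline
Singularity type & Number of lines & Result\\
\hline\hline
$2\mathbf{A}_2$ & $7$ & Theorem \ref{main}\\
$\mathbf{D}_4$ & $6$ & \cite{LB14}\\
$2\mathbf{A}_2+\mathbf{A}_1$ & $5$ & \cite{LB12}\\
$\mathbf{D}_5$ & $3$ & \cite{BrD}\\
$3\mathbf{A}_2$ & $3$ & \cite{BT}, \cite{BDLWZ}\\
$\mathbf{A}_5+\mathbf{A}_1$ & $2$ & \cite{BaD}\\
$\mathbf{E}_6$ & $1$ & \cite{BBD}\\
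\hline
\end{tabular}

\smallskip
\textsc{Table} 1. Manin's conjecture for singular cubic surfaces.
\medskip
\end{center}

The closest relatives of $V$ in the literature are the quartic del Pezzo surfaces of type $2\mathbf{A}_1$ treated in \cite{BBP} and \cite{Lo}. There one is led to divisor sums over the values of a binary form, which can be handled by lattice point counting as in Daniel's work \cite{Da}. For $V$, one argument of the form is confined to a sparse set. When $\lambda=0$ and $\Delta=-1$, the extreme case is
\[
\sum_{r\leq N}\ \sum_{1\leq v\leq N^2}\tau\big(v(v^2+r^4)\big).
\]
Here the moduli to be considered are as large as the number $N^3$ of terms, and far larger than the range of either variable.

In general we have to count the $v$ of size $X$ such that $a\mid v-\lambda u$ and $d\mid v^2-\Delta u^2$. The integer $u=s_1s_2r^2$ has size $X$, and $a$ and $d$ go up to $X^{1/2}$ and $X$. We estimate the error only on average over $s_1$, $s_2$ and $r$. Averaging the error in a congruence over variables whose squares divide its coefficients is a device used in \cite{LB14}, by means of the geometry of numbers. Here we regard $u$ as the index of a Hecke operator acting on automorphic forms of level $a^2$. Waldspurger's formula, Deligne's theorem and the spectral large sieve then give square-root cancellation for the cuspidal part of the count, in mean square over all $u\leq X$. This is just enough to pass to any set of at least $X^{1/2}$ values of $u$. The outcome, Lemma \ref{key}, says that the count hardly changes when $d$ is rescaled. We may therefore move $d$ to a range where counting is elementary.

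Several of these ingredients are borrowed. Hecke operators are used to count points on homogeneous spaces in \cite{COU}. Waldspurger's formula is combined with moments of $L$-functions to study Heegner points of large level in \cite{LMY}, and the spectral large sieve is applied to triple divisor sums with an averaged shift in \cite{Bl}. Our treatment of periods follows \cite{MV}.

We prove the following theorem.

\begin{theorem}\label{main}
Let $\lambda,\Delta\in\Z$, with $\Delta$ not a square. As $B\to\infty$,
\[
N_{U,H}(B)=c_{V,H}B(\log B)^5(1+o(1)),
\]
where $c_{V,H}>0$ is the constant predicted by Peyre.
\end{theorem}

A linear change of variables over $\Q$ brings any surface $x_0x_1x_2=F(x_0,x_3)$ to the above shape, provided that $F$ is the product of a linear form not proportional to $x_0$ and an irreducible quadratic form. Our method does not apply to irreducible cubic forms $F$. The connected automorphism group of $V$ is $\mathbb{G}_m$ (see \cite{CP}), so results on equivariant compactifications do not cover Theorem \ref{main}.

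Section 2 contains the analytic estimates. We parametrize the rational points in Section 3, compute the expected constant in Section 4, and prove the theorem in Section 5.

Implied constants may depend on $\lambda$, $\Delta$, an arbitrarily small $\eps>0$, and fixed smooth weights. The letter $C\geq1$ denotes an absolute constant which may change from line to line. We let $\eta$ be the quadratic character of $E=\Q(\sqrt\Delta)$, we write $\tau(n)=\tau(|n|)$, and we put
\[
F_1=v-\lambda u,\qquad F_2=v^2-\Delta u^2,\qquad f(\nu)=(\nu-\lambda)(\nu^2-\Delta),\qquad R=|\lambda^2-\Delta|.
\]
If $(u,v)=1$, then $(F_1F_2,u)=1$ and $(F_1,F_2)\mid R$.

\section{Preliminaries}

\subsection{Congruences on an affine quadric}

Let $\mathcal{Q}$ be the variety of $2\times2$ matrices $M$ with $\tr M=0$ and $M^2=\Delta$. The group $G=\mathrm{PGL}_2$ acts on it by conjugation. Choosing a cyclic vector, we see that this action is transitive over $\Q$ and its completions, and also over $\F_p$ and $\Z_p$ for $p\nmid2\Delta$. Put
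\[
M_0=\begin{pmatrix}0&\Delta\\1&0\end{pmatrix},\qquad h(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.
\]
The stabilizer $T$ of $M_0$ is a torus with $T(\Q)=E^\times/\Q^\times$. We let $D$ be the diagonal torus.

For $p\nmid2\Delta R$, let $I_p$ be the indicator function of the $k\in G(\F_p)$ with $(k^{-1}M_0k)_{11}=\lambda$. Its mean value is
\[
\iota_p=\frac{p-1}{p(p+\eta(p))}\leq\frac1p.
\]
The next lemma is of the same nature as Katz's bound for Soto-Andrade sums \cite{Ka}.

\begin{lemma}\label{finite}
For $p\nmid2\Delta R$ and every unitary representation $\sigma$ of $G(\F_p)$,
\[
\bigg\|\frac1{\#G(\F_p)}\sum_{k}(I_p(k)-\iota_p)\sigma(k)\bigg\|\ll p^{-3/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $p\geq5$ and that $\sigma$ is irreducible and non-trivial. As $p\nmid R$, the $M\in\mathcal{Q}(\F_p)$ with $M_{11}=\lambda$ form one orbit under $D(\F_p)$. Let $M_1=k_0^{-1}M_0k_0$ be one of them and let $T'$ be its stabilizer. The support of $I_p$ is $k_0T'(\F_p)D(\F_p)$. So our operator is $\iota_p\sigma(k_0)e_{T'}e_D$, where $e_{T'}$ and $e_D$ are the projections onto invariant vectors. We have
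\[
\|e_{T'}e_D\|^2\leq\mathfrak{t}(\sigma):=\tr(e_{T'}e_D)=\frac1{\#T'(\F_p)\#D(\F_p)}\sum_{t,h}\tr\sigma(th),
\]
and it suffices to show that $\mathfrak{t}(\sigma)\ll1/p$.

Let $\Gamma$ be $\F_p^\times$ or the norm one subgroup of $\F_{p^2}^\times$. Let $\omega$ be a character of $\Gamma$, with $\omega^2\neq1$ in the second case, and let $\sigma_\omega$ be the associated induced or cuspidal representation, of degree $p\pm1$. Every irreducible representation occurs in some $\sigma_\omega$. The character of $\sigma_\omega$ is bounded by $2$ away from the identity. At an element $g$ whose eigenvalues have ratio $z\neq\pm1$, it equals $\pm(\omega(z)+\omega(z^{-1}))$ if $z\in\Gamma$, the sign depending only on $\Gamma$, and it vanishes otherwise. Note that $(\tr g)^2/(4\det g)=\zeta(z)$, where $\zeta(z)=(z+2+z^{-1})/4$.

The non-trivial elements of the two tori are $t=x+M_1$ and $h=y+\mathrm{diag}(1,-1)$, and $th=1$ only if $t=h=1$. The condition $(\tr th)^2/(4\det th)=\zeta$ reads
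\[
(xy+\lambda)^2=\zeta(x^2-\Delta)(y^2-1).
\]
It has $O(p)$ solutions for every $\zeta$. If $\zeta\notin\{0,1,\lambda^2/\Delta\}$, we take the discriminant in $x$ and find that the number of pairs $(t,h)$ is $p-\mathfrak{a}(\zeta)+O(1)$. Here $\mathfrak{a}(\zeta)$ is the trace of Frobenius of the genus one curve
\[
w^2=\zeta(y^2-1)\big((\zeta-1)\Delta y^2+\lambda^2-\zeta\Delta\big).
\]
Omitting $O(1)$ values of $z$, we obtain
\[
\sum_{t,h}\tr\sigma_\omega(th)=\pm\sum_{z\in\Gamma}\omega(z)\big(p-\mathfrak{a}(\zeta(z))\big)+O(p).
\]
Since $p\nmid R$, this family of curves has non-constant $j$-invariant. Its $H^1$ is a tame sheaf of weight one whose geometric monodromy is Zariski dense in $\mathrm{SL}_2$ \cite[\S3.5]{De}. It stays geometrically irreducible when pulled back by $z\mapsto\zeta(z)$ and twisted by the tame rank one sheaf attached to $\omega$. The resulting sheaf has $H^0_c=H^2_c=0$ and $\dim H^1_c\ll1$. Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De} now gives $\sum_z\omega(z)\mathfrak{a}(\zeta(z))\ll p$.

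Thus $\mathfrak{t}(\sigma_\omega)\ll1/p$ for $\omega\neq1$, and $\mathfrak{t}(\sigma_1)=1+O(1/p)$. The function $\mathfrak{t}$ is additive and non-negative, and the trivial constituent of $\sigma_1$ contributes $1$. The lemma follows.
\end{proof}

Let $\mathcal{H}_n$ be the Hecke operators, normalized so that $\mathcal{H}_p$ is the sum over the $p+1$ neighbours and $\mathcal{H}_p\mathcal{H}_{p^k}=\mathcal{H}_{p^{k+1}}+p\mathcal{H}_{p^{k-1}}$ for $k\geq1$. The following identity is classical.

\begin{lemma}\label{hecke}
Let $p\nmid2\Delta$, and let $\mathbf{1}_k$ be the indicator function of the $M\in\mathcal{Q}(\Q_p)$ with $p^kM$ integral. For $k\geq1$ we have $\mathbf{1}_k=(\mathcal{H}_{p^k}-\eta(p)\mathcal{H}_{p^{k-1}})\mathbf{1}_0$.
\end{lemma}

\begin{proof}
Define the level of $M$ as the least $j\geq0$ with $p^jM$ integral. If $j\geq1$, one neighbour of $M$ has level $j-1$ and the others have level $j+1$. If $j=0$, then $1+\eta(p)$ neighbours have level $0$ and the others have level $1$. Hence $\mathcal{H}_p\mathbf{1}_0=\mathbf{1}_1+\eta(p)\mathbf{1}_0$ and $\mathcal{H}_p\mathbf{1}_k=\mathbf{1}_{k+1}+p\mathbf{1}_{k-1}$ for $k\geq1$. We conclude by induction.
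\end{proof}

\subsection{Toric periods}

We write $[G]=G(\Q)\backslash G(\A)$, and similarly $[T]$, which is compact. Haar measures on $G(\Q_p)$ give mass one to $G(\Z_p)$, and those on $p$-adic tori give mass one to the maximal compact subgroup. Let $K(N)\subset G(\widehat\Z)$ be the principal congruence subgroup. Let $\Box=1-\sum X_i^2$, where $(X_i)$ is a basis of $\mathfrak{sl}_2(\R)$ which is orthonormal for the Euclidean inner product on matrices.

Below, $\pi$ is either a cuspidal representation of $G(\A)$, or the representation unitarily induced from $\chi|\cdot|^{it}$, for a Dirichlet character $\chi$ and $t\in\R$. In the second case $L(\frac12,\pi)=|L(\frac12+it,\chi)|^2$, norms are taken in the induced model, and the value of $\phi\in\pi$ at a point of $[G]$ means the value of its Eisenstein series. We let $\Lambda_\pi\geq1$ be the least eigenvalue of $\Box$ on $\pi$, and we put
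\[
\mathcal{L}(\pi)=|L(\tfrac12,\pi)L(\tfrac12,\pi\otimes\eta)|^{1/2}.
\]
For $(n,N)=1$, the operator $\mathcal{H}_n$ acts on the $K(N)$-fixed vectors of $\pi$ by $n^{1/2}\lambda_\pi(n)$.

\begin{lemma}\label{period}
Let $\phi\in\pi$ be smooth and fixed by $K(N)$. Then
\begin{equation}\label{periodT}
\int_{[T]}\phi(t)\,\D t\ll(N\Lambda_\pi)^\eps\mathcal{L}(\pi)\|\Box\phi\|.
\end{equation}
If $\pi$ is cuspidal and $\chi$ is a unitary character of $\Q^\times\backslash\A^\times$ of conductor dividing $N$, then
\begin{equation}\label{periodD}
\int_{\Q^\times\backslash\A^\times}\phi(h(y))\chi(y)\,\D^\times y\ll(N\Lambda_\pi)^\eps|L(\tfrac12,\pi\otimes\chi)|\,\|\Box\phi\|.
\end{equation}
\end{lemma}

\begin{proof}
Let $S$ consist of $\infty$ and the primes dividing $2\Delta N$. For cuspidal $\pi$, Waldspurger's formula \cite{Wa}, \cite{II} states that
\[
\bigg|\int_{[T]}\phi\bigg|^2=c_S\frac{L^S(\frac12,\pi)L^S(\frac12,\pi\otimes\eta)}{L^S(1,\pi,\mathrm{Ad})}\int_{T(\Q_S)}\langle\pi(t)\phi,\phi\rangle\,\D t,
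\]
where $c_S\ll N^\eps$ depends only on $S$, $E$ and the measures. For an Eisenstein series the period unfolds to an integral over $T(\A)$. This gives Hecke's formula, which is the same identity with denominator $|L^S(1+2it,\chi^2)|^2$. The Hecke--Jacquet--Langlands integral gives the corresponding identity for $D$, with numerator $|L^S(\frac12,\pi\otimes\chi)|^2$ and with $\chi$ inserted in both integrals; see \cite{MV}.

The denominators are $\gg(N\Lambda_\pi)^{-\eps}$, by \cite{HL} and by Siegel's theorem. Since every local component of $\pi$ is $7/64$-tempered \cite{Ki}, restoring the missing Euler factors costs $O(N^\eps)$.

It remains to bound the local integrals. At a place where the torus is compact, the integral is $O(\|\phi\|^2)$. Otherwise we conjugate the torus to $D$, by an element of $G(\Z_p)$ if $p\nmid2\Delta$, and use the decay of matrix coefficients \cite[\S2.5]{MV}. If $p^j\,\|\,N$ and $y\in\Q_p^\times$, this gives
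\[
\langle\pi(h(y))\phi,\phi\rangle\ll\min\big(1,p^{3j-|\ord_py|/5}\big)\|\phi\|^2,
\]
whose integral is $O((j+1)\|\phi\|^2)$. At infinity it gives the integrable bound $\max(|y|,|y|^{-1})^{-1/5}\|\Box\phi\|^2$. Norms of Hermitian forms are multiplicative in tensor products, so the integral over $\Q_S$ is $O(N^\eps\|\Box\phi\|^2)$.
\end{proof}

Let $\mathcal{F}(N,\Lambda)$ be the set of cuspidal $\pi$ with conductor dividing $N$ and $\Lambda_\pi\leq\Lambda$. The large sieve of Deshouillers and Iwaniec \cite[Theorem 2]{DI}, together with the bound $L(1,\pi,\mathrm{Ad})\ll(N\Lambda)^\eps$, gives
\begin{equation}\label{sieve}
\sum_{\pi\in\mathcal{F}(N,\Lambda)}\bigg|\sum_{n\leq X}\alpha_n\lambda_\pi(n)\bigg|^2\ll\Lambda^C(NX)^\eps(N+X)\sum_{n\leq X}|\alpha_n|^2.
\end{equation}
A standard consequence is that, for any Dirichlet character $\chi$ modulo $q$,
\begin{equation}\label{fourth}
\sum_{\pi\in\mathcal{F}(N,\Lambda)}|L(\tfrac12+it,\pi\otimes\chi)|^4\ll\big(q\Lambda(1+|t|)\big)^CN^{1+\eps}.
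\end{equation}
Indeed, the approximate functional equation has length $N^{1/2+\eps}(q\Lambda(1+|t|))^C$. One separates the primes dividing $q$, squares using the Hecke relations, and applies \eqref{sieve}. In the same way, orthogonality of characters gives the classical bound
\begin{equation}\label{dirichlet}
\sum_{\mathrm{cond}(\chi)\mid N}|L(\tfrac12+it,\chi)|^4\ll(1+|t|)^CN^{1+\eps}.
\end{equation}

\subsection{The error term}

Fix a smooth compactly supported function $W$ on $\mathcal{Q}(\R)$. Let $q\geq1$ be a multiple of $2\Delta R$, let $a\geq1$ be squarefree and coprime to $q$, and let $\kappa$ be a function on $(\Z/q\Z)^4$ with $|\kappa|\leq1$. For an integer $u\geq1$ and a real number $Y>0$, put
\[
S(u,Y)=\sum_{\substack{v,d,d'\in\Z\\ dd'=v^2-\Delta u^2\\ v\equiv\lambda u\ (\mathrm{mod}\ a)}}\kappa(u,v,d,d')\,W\left(\frac1u\begin{pmatrix}v&-d/Y\\Yd'&-v\end{pmatrix}\right).
\]
We write $Y^*=\max(Y,1/Y)$. The following lemma is the main analytic input.

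\begin{lemma}\label{key}
Let $X\geq a^2$, and let $\mathcal{U}$ be any set of positive integers $u\leq X$ with $(u,a)=1$ and $(u,q^\infty)\mid q$. Then
\[
\sum_{u\in\mathcal{U}}|S(u,Y)-S(u,1)|\ll q^CX^\eps\left(X\Big(\frac{\#\mathcal{U}}a\Big)^{1/2}+X^{1/2}\Big(1+\frac{Y^*}a\Big)^{1/2}\#\mathcal{U}\right).
\]
\end{lemma}

\begin{proof}
Write $u=u_0n$ with $u_0\mid q$ and $(n,qa)=1$. At the cost of a factor $q^2$, we fix $u_0$ and the class of $n$ modulo $q$. We sum over $M=\frac1u\left(\begin{smallmatrix}v&-d\\d'&-v\end{smallmatrix}\right)\in\mathcal{Q}(\Q)$. The weight $\kappa$ then becomes a function $\Phi_q$ on $\prod_{p\mid q}\mathcal{Q}(\Q_p)$. It is bounded by $1$, supported where $u_0M$ is integral, and invariant under $K(q)$.

For $c\mid a$, define a function on $\mathcal{Q}(\A)$ and a function on $[G]$ by
\[
\Phi^c=W\,\Phi_q\prod_{p\nmid q}\mathbf{1}_{\mathcal{Q}(\Z_p)}\prod_{p\mid c}\big(\mathbf{1}_{M_{11}\equiv\lambda\ (p)}-\iota_p\big),\qquad P^c(g)=\sum_{M\in\mathcal{Q}(\Q)}\Phi^c(g^{-1}Mg).
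\]
Let $h(Y)$ be placed at the real place. Lemma \ref{hecke} gives
\begin{equation}\label{expand}
S(u_0n,Y)=\sum_{c\mid a}\bigg(\prod_{p\mid a/c}\iota_p\bigg)\sum_{j\mid n}\mu(j)\eta(j)(\mathcal{H}_{n/j}P^c)(h(Y)),
\end{equation}
and the product in brackets is at most $c/a$.

Fix $c$ and write $P=P^c$. This function is smooth, and it has compact support because $[T]$ is compact. It is invariant under the group $K_c$ of elements of $K(q)$ which are diagonal modulo $c$. We split $P$ into its one-dimensional, cuspidal and Eisenstein parts. The one-dimensional representations are quadratic characters of the determinant. They take the same value at $h(Y)$ and $h(1)$, so they do not contribute to $S(u,Y)-S(u,1)$.

\emph{The spectral components.} Let $P_\pi\in\pi$ be the component of $P$ in $\pi$. If it is non-zero, then either $\pi$ is cuspidal of conductor dividing $(qc)^2$, or $\pi$ is induced from a character of conductor dividing $qc$. For $\phi\in\pi$ fixed by $K(qc)$, unfolding gives
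\[
\int_{[G]}\phi\,\overline{P}=\int_{T(\A)\backslash G(\A)}\overline{\Phi^c(g^{-1}M_0g)}\int_{[T]}\phi(tg)\,\D t\,\D g.
\]
At $p\nmid qc$, the outer integration leaves $\phi$ unchanged. At $p\mid c$, it applies to $\phi$ the operator of Lemma \ref{finite}. At infinity, $g$ runs over a fixed compact set.

At $p\mid q$, suppose that $u_0M$ is integral. The binary form $e\mapsto\det(e,u_0Me)$ has discriminant $4\Delta u_0^2$, so it takes a value dividing this number at some $e\in\Z_p^2$. The integral matrix with columns $u_0e$ and $u_0Me$ conjugates $M$ to $M_0$, and its determinant divides $q^5$. So the integration at the primes dividing $q$ is over a set of measure $O(q^C)$, and the translates of $\phi$ which occur are fixed by $K(q^6c)$.

The same remarks apply to $\Box^jP$, which is obtained by replacing $W$ with a derivative. We deduce from \eqref{periodT} that
\[
\langle\phi,\Box^jP_\pi\rangle\ll_jq^Cc^{-3/2+\eps}\Lambda_\pi^\eps\mathcal{L}(\pi)\|\Box\phi\|.
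\]
We take $\phi=\Box^{j-2}P_\pi$ with $j$ large, and use that $\Box\geq\Lambda_\pi$ on $\pi$. This yields, for every $j\geq0$,
\begin{equation}\label{component}
\|\Box^jP_\pi\|\ll_jq^Cc^{-3/2+\eps}\Lambda_\pi^{-j}\mathcal{L}(\pi).
\end{equation}

\emph{The cuspidal part.} The function $y\mapsto P_\pi(h(y))$ is invariant under the $y\in\widehat\Z^\times$ with $y\equiv1\pmod q$. So only characters modulo $q$, rather than modulo $qc$, occur in its Mellin expansion. Applying \eqref{periodD} to $P_\pi$ and to its derivatives along $D(\R)$, we find that uniformly in $Y$,
\[
P_\pi(h(Y))\ll_jq^Cc^{-3/2+\eps}\Lambda_\pi^{-j}\mathcal{L}(\pi)\sum_{\chi\ (\mathrm{mod}\ q)}\int_\R\frac{|L(\frac12+it,\pi\otimes\chi)|}{(1+|t|)^j}\,\D t.
\]
By H\"older's inequality and \eqref{fourth} with $N=(qc)^2$, it follows that
\[
\sum_{\pi\text{ cuspidal}}\Lambda_\pi^j|P_\pi(h(Y))|^2\ll_jq^Cc^{-1+\eps}.
\]
We now apply the dual form of \eqref{sieve} to dyadic ranges of $\Lambda_\pi$. As $c^2\leq X$, we get, for $X'\leq X$,
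\[
\sum_{\substack{m\leq X'\\(m,qa)=1}}|(\mathcal{H}_mP_{\mathrm{cusp}})(h(Y))|^2\leq X'\sum_{m\leq X'}\bigg|\sum_\pi\lambda_\pi(m)P_\pi(h(Y))\bigg|^2\ll\frac{q^CX'X^{1+\eps}}c.
\]
We use this in \eqref{expand} with $X'=X/j$, after Cauchy's inequality in the pair $(n,j)$. The cuspidal part contributes to the sum over $\mathcal{U}$ an amount
\[
\ll q^CX^\eps\sum_{c\mid a}\frac ca\,X\Big(\frac{\#\mathcal{U}}c\Big)^{1/2}\ll q^CX^{1+\eps}\Big(\frac{\#\mathcal{U}}a\Big)^{1/2}.
\]

\emph{The Eisenstein part.} Plancherel's formula, \eqref{component} and \eqref{dirichlet} give $\|\Box P_{\mathrm{Eis}}\|^2\ll q^Cc^{-2+\eps}$. On the continuous spectrum, $\mathcal{H}_m$ has norm at most $m^{1/2}\tau(m)$.

The index of $K_c$ in $G(\widehat\Z)$ is $O(q^3c^{2+\eps})$. The elements $\gamma$ of $G(\Q)\cap K_c$ lie in $\mathrm{PGL}_2(\Z)$ and have off-diagonal entries divisible by $c$. So $h(Y)^{-1}\gamma h(Y)$ lies in a given compact set for only $O(1+Y^*/c)$ of them. Sobolev's inequality on a ball in the three-dimensional group $G(\R)$ therefore gives
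\[
|\varphi(h(Y))|^2\ll q^3c^{2+\eps}(1+Y^*/c)\|\Box\varphi\|^2
\]
for every smooth $K_c$-invariant vector $\varphi\in L^2([G])$. Thus, for $m\leq X$ coprime to $qa$,
\[
\frac ca(\mathcal{H}_mP_{\mathrm{Eis}})(h(Y))\ll q^CX^{1/2+\eps}(1+Y^*/a)^{1/2}.
\]
Inserting this in \eqref{expand} completes the proof.
\end{proof}

\subsection{Divisor sums}

Let $\varrho(d)$ be the number of square roots of $\Delta$ modulo $d$. Then $\varrho(p^j)\ll1$, and $\varrho(p)=1+\eta(p)$ for $p\nmid2\Delta$. Hence $\sum_{d\leq N}\varrho(d)/d\ll\log N$ for $N\geq2$. We need upper bounds which are uniform in $u$, and we obtain them by the method of Erd\H{o}s \cite{Er}.

\begin{lemma}\label{erdos}
Let $N\geq2$ and $1\leq u\ll N^2$. Let $I$ be an interval of length at most $N$ whose elements are $O(N^2)$, and let $\mathcal{N}$ be a set of positive integers not exceeding $N^{3/4}$. If $v$ runs over the integers of $I$ with $(u,v)=1$ and $F_1\neq0$, then
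\begin{align}
\sum_v\tau(F_1)\tau(F_2)&\ll N(\log N)^2,\label{E1}\\
\sum_v\tau(F_2)\,\#\{a\in\mathcal{N}:a\mid F_1\}&\ll N\log N\sum_{a\in\mathcal{N}}\frac1a,\label{E2}\\
\sum_v\tau(F_1)\,\#\{d\in\mathcal{N}:d\mid F_2\}&\ll N\log N\sum_{d\in\mathcal{N}}\frac{\varrho(d)}d.\label{E3}
\end{align}
\end{lemma}

\begin{proof}
Put $N_1=N^{1/4}$. We may assume that $N$ is large, so that $|F_i|\leq N_1^{17}$. Let $P^+(m)$ be the largest prime factor of $m$. Put $\varpi(m)=1$ for $m\leq N_1^{1/4}$, and otherwise
\[
\varpi(m)=\min\big(2^{17\log N_1/\log P^+(m)},N_1^{1/20}\big).
\]
We claim that for $n\leq N_1^{17}$,
\begin{equation}\label{majorant}
\tau(n)\ll\sum_{m\mid n,\ m\leq N_1}\varpi(m).
\end{equation}
This is clear if $n\leq N_1$. Otherwise list the prime factors of $n$ in increasing order, with multiplicity. Let $n_1$ be the longest initial product not exceeding $N_1$, and let $p$ be the next prime in the list. If $p>N_1^{1/2}$, then $\tau(n)\ll\tau(n_1)$. If not, then $n_1>N_1^{1/2}$. At least half of the divisors $m$ of $n_1$ then exceed $N_1^{1/4}$, and each of these satisfies $\tau(n/n_1)\ll\varpi(m)$. This proves \eqref{majorant}.

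Next, $\sum_{m\leq N_1}\varpi(m)\varrho(m)/m\ll\log N$, and likewise with $1$ in place of $\varrho$. To see this, consider the $m>N_1^{1/4}$ with $N_1^{1/(k+1)}<P^+(m)\leq N_1^{1/k}$, where $1\leq k\leq(\log N_1)/300$. Rankin's trick with exponent $100k/\log N_1$ bounds their contribution by $O(2^{17k}e^{-25k}\log N)$. The remaining $m>N_1^{1/4}$ have $P^+(m)\ll1$, and they contribute $O(N_1^{1/20-1/12})$.

Finally, let $ad\leq N$. The conditions $a\mid F_1$ and $d\mid F_2$ force $(ad,u)=1$ and $(a,d)\mid R$, so they hold for $O(N\varrho(d)/(ad))$ of our $v$. The three bounds follow on applying \eqref{majorant} to each divisor function.
\end{proof}

\section{The torsor parametrization}

For $\s=(s_1,s_2,r)$ we always write $u=s_1s_2r^2$. Let $\mathcal{Z}$ be the set of integer tuples $\z=(\s,v,m_1,m_2)$ with $s_1,s_2,r,m_1>0$ and $m_2\neq0$, such that
\begin{equation}\label{torsor}
m_1m_2=F_1F_2,\qquad\mu(s_1s_2)^2=1,\qquad(u,v)=1.
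\end{equation}
For $\z\in\mathcal{Z}$, let $n(\z)$ be the number of $(t_1,t_2)\in\Z_{>0}^2$ satisfying the coprimality conditions
\begin{equation}\label{coprime}
(t_1,t_2)=(t_1,s_2m_2)=(t_2,s_1m_1)=1
\end{equation}
and the height conditions
\begin{equation}\label{height}
s_1t_1^2m_1\leq B,\qquad s_2t_2^2|m_2|\leq B,\qquad s_1s_2rt_1t_2\max(u,|v|)\leq B.
\end{equation}

\begin{lemma}\label{param}
We have $N_{U,H}(B)=2\sum_{\z\in\mathcal{Z}}n(\z)$.
\end{lemma}

\begin{proof}
Represent a point of $U(\Q)$ by a primitive vector with $x_0>0$. Changing the signs of $x_1$ and $x_2$, we may assume that $x_1>0$, which accounts for the factor $2$. Write $(x_0,x_3)=(gu,gv)$ with $g>0$ and $u$, $v$ coprime. Then $ux_1x_2=g^2F_1F_2$, so $u\mid g^2$. Write $u=sr^2$ with $s$ squarefree. Then $g=srt$ for an integer $t$, and $x_1x_2=st^2F_1F_2$.

By primitivity, each prime factor of $st$ divides exactly one of $x_1$ and $x_2$. This determines factorizations $s=s_1s_2$ and $t=t_1t_2$ such that
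\[
(x_0,x_1,x_2,x_3)=(s_1s_2rt_1t_2u,\ s_1t_1^2m_1,\ s_2t_2^2m_2,\ s_1s_2rt_1t_2v)
\]
and such that \eqref{torsor} and \eqref{coprime} hold. Conversely, these conditions make the vector primitive, because $(m_1m_2,u)=1$. Its height is at most $B$ exactly when \eqref{height} holds.
\end{proof}

For real $\nu$ with $f(\nu)\neq0$, let $\mathcal{A}(\nu)$ be the area of
\[
\{(y_1,y_2)\in\R_{>0}^2:y_1\leq1,\ y_2\leq|f(\nu)|^{-1/2},\ y_1y_2\max(1,|\nu|)\leq1\}.
\]
This function is positive and continuous, and
\begin{equation}\label{area}
\mathcal{A}(\nu)\ll\min\big(|f(\nu)|^{-1/2},\log(2+|f(\nu)|^{-1})\big).
\end{equation}
Let $\theta_p(n_1,n_2)$ be $1-p^{-2}$, $1-p^{-1}$ or $(1-p^{-1})^2$, according as $p$ divides none, one or both of $n_1$ and $n_2$. Put $\theta=\prod_p\theta_p$ and $J_i=(B/(s_i|m_i|))^{1/2}$.

\begin{lemma}\label{tsum}
We have $n(\z)=0$ unless $J_1,J_2\geq1$ and $u,|v|\leq B$. When these conditions hold,
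\[
n(\z)\leq\frac{B\mathcal{A}(v/u)}{s_1s_2ru},\qquad n(\z)=\theta(s_1m_1,s_2m_2)\frac{B\mathcal{A}(v/u)}{s_1s_2ru}+O\big(B^\eps(J_1+J_2)\big).
\]
\end{lemma}

\begin{proof}
Since $J_1J_2|f(v/u)|^{1/2}=B/(s_1s_2ru)$, the region \eqref{height} has area $B\mathcal{A}(v/u)/(s_1s_2ru)$. It is stable under decreasing either coordinate. So the number of its integer points with $k_i\mid t_i$ is at most the area divided by $k_1k_2$, and differs from this by $O(J_1/k_1+J_2/k_2)$. M\"obius inversion of \eqref{coprime} gives the lemma, since $\theta_p(s_1m_1,s_2m_2)$ is the density of \eqref{coprime} at $p$.
\end{proof}

\section{Calculation of Peyre's constant}

Peyre's constant is $c_{V,H}=\alpha(\widetilde V)\beta(\widetilde V)\omega_H(\widetilde V)$. The functions $x_1/x_0$ and $\nu=x_3/x_0$ identify $U$ with $\mathbb{G}_m\times\{f\neq0\}$. So $V$ is rational over $\Q$, and $\beta(\widetilde V)=1$.

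The complement of $U$ in $\widetilde V$ has nine components over $\Q$. They are the four $(-2)$-curves $\mathsf{S}_i$ and $\mathsf{T}_i$, the line $\mathsf{R}$ joining the singular points, the rational lines $\mathsf{L}_i$ in $x_i=0$, and the pairs $\mathsf{Q}_i$ of conjugate lines in $x_i=0$, for $i\in\{1,2\}$. Resolving the two singularities, and putting $\mathsf{N}=\mathsf{T}_1+\mathsf{T}_2+\mathsf{S}_1+\mathsf{S}_2+\mathsf{R}$, we find
\begin{align*}
\Div(x_0)&=\mathsf{N}+\mathsf{S}_1+\mathsf{S}_2+2\mathsf{R},&\Div(x_i)&=2\mathsf{T}_i+\mathsf{S}_i+\mathsf{L}_i+\mathsf{Q}_i,\\
\Div(x_3-\lambda x_0)&=\mathsf{N}+\mathsf{L}_1+\mathsf{L}_2,&\Div(x_3^2-\Delta x_0^2)&=2\mathsf{N}+\mathsf{Q}_1+\mathsf{Q}_2.
\end{align*}
We have $\Pic(U)=0$, and the units of $U$ are generated by the constants, $x_1/x_0$, $\nu-\lambda$ and $\nu^2-\Delta$. Hence $\mathsf{S}_1,\mathsf{S}_2,\mathsf{R},\mathsf{L}_1,\mathsf{Q}_1,\mathsf{T}_1$ is a basis of $\Pic(\widetilde V)$. The effective cone is generated by the nine components, since over $\overline{\Q}$ it is generated by the negative curves \cite{DJT}.

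Let $\xi_1,\dots,\xi_6$ be the values of a linear form on this basis. For $\bxi=(\xi_1,\dots,\xi_5)$, put
\[
\upsilon=\xi_1+\xi_2+2\xi_3,\qquad\ell_1=\xi_1+\xi_4+\xi_5,\qquad\ell_2=\xi_2+3\upsilon-\xi_4-\xi_5.
\]
The form takes the values $\upsilon-\xi_4$, $2\upsilon-\xi_5$ and $2\xi_6+\ell_1$ on $\mathsf{L}_2$, $\mathsf{Q}_2$ and $-K_{\widetilde V}$. When the last of these is $1$, its value on $\mathsf{T}_i$ is $(1-\ell_i)/2$. Therefore $\alpha(\widetilde V)=\frac12\vol(\mathcal{P})$, where
\[
\mathcal{P}=\{\bxi\in\R_{\geq0}^5:\xi_4\leq\upsilon,\ \xi_5\leq2\upsilon,\ \ell_1\leq1,\ \ell_2\leq1\}.
\]

The geometric Picard group has $L$-function $\zeta(s)^6L(s,\eta)$, so
\[
\omega_H(\widetilde V)=\omega_\infty L(1,\eta)\prod_p\Big(1-\frac1p\Big)^6\Big(1-\frac{\eta(p)}p\Big)\omega_p.
\]
As the resolution is crepant, the densities can be computed on the affine cone over $V$, with the Leray form
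\[
\frac{\D x_0\,\D x_1\,\D x_3}{x_0x_1}=\frac{\D x_0\,\D x_1\,\D\nu}{x_1}.
\]
Thus $\omega_\infty$ is half the measure of the set $\max|x_i|\leq1$, and $(1-1/p)\omega_p$ is the measure of the set of primitive vectors over $\Z_p$.

We now express the constant in the form in which it will arise. Let $\vartheta=\prod_p\vartheta_p$ be either $\theta$ or the constant function $1$. For $\s\in\Z_p^3$, put $\sigma_p(\s)=0$ if $p^2\mid s_1s_2$, and otherwise
\[
\sigma_p(\s)=\int_{\substack{v\in\Z_p\\p\nmid(u,v)}}\ \sum_{\substack{k_1,k_2\geq0\\k_1+k_2=\ord_p(F_1F_2)}}\vartheta_p(s_1p^{k_1},s_2p^{k_2})\,\D v.
\]
This is bounded and depends only on the valuations of $s_1$, $s_2$ and $r$. If $p^2\nmid s_1s_2$, then
\begin{equation}\label{sigma}
\sigma_p(\s)=\begin{cases}1+(2+\eta(p))/p+O(p^{-2})&\text{if }p\nmid u,\\1+O(p^{-1})&\text{if }p\mid u.\end{cases}
\end{equation}
For $\s\in\Z_{>0}^3$ we put
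\[
\mathfrak{S}_\vartheta(\s)=L(1,\eta)\prod_p\Big(1-\frac1p\Big)^2\Big(1-\frac{\eta(p)}p\Big)\sigma_p(\s).
\]
We define $\mathfrak{S}_\vartheta$ by the same formula, with $\sigma_p=\int_{\Z_p^3}\sigma_p(\s)\,\D\s$ in place of $\sigma_p(\s)$.

\begin{lemma}\label{constant}
We have $c_{V,H}=2\vol(\mathcal{P})\,\mathfrak{S}_\theta\int_\R\mathcal{A}(\nu)\,\D\nu$.
\end{lemma}

\begin{proof}
In $\omega_\infty$ we restrict to $x_0,x_1>0$ and substitute $x_0=y_1y_2$ and $x_1=y_1^2$. This gives $\omega_\infty=4\int\mathcal{A}$. It remains to show that $\sigma_p=(1-1/p)^4\omega_p$ when $\vartheta=\theta$.

For $\nu\in\Q_p$ with $f(\nu)\neq0$, let $\Omega(\nu)$ be the sum of $|x_0|_p$ over the pairs $(\ord_px_0,\ord_px_1)$ for which $(x_0,x_1,x_0^2f(\nu)/x_1,\nu x_0)$ is integral and primitive. Then $\omega_p=(1-1/p)\int\Omega(\nu)\,\D\nu$.

In $\sigma_p$, we write $\theta_p$ as the measure of the $(t_1,t_2)\in\Z_p^2$ satisfying \eqref{coprime}, and we substitute $v=u\nu$. Each admissible choice of the valuations of $s_1,s_2,r,t_1,t_2,m_1$ contributes
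\[
(1-1/p)^5|s_1s_2rt_1t_2u|_p\,\D\nu=(1-1/p)^5|x_0|_p\,\D\nu.
\]
The proof of Lemma \ref{param}, read over $\Z_p$, shows that for fixed $\nu$ these choices correspond bijectively to the pairs above. Hence $\sigma_p=(1-1/p)^5\int\Omega(\nu)\,\D\nu$, as required.
\end{proof}

\section{Proof of the main theorem}

\subsection{Restriction of the domain}

For $\z\in\mathcal{Z}$ we put
\[
a=(m_1,F_1),\qquad b=F_1/a,\qquad d=m_1/a,\qquad d'=F_2/d.
\]
For fixed $\s$ and $v$, this identifies the pairs $(m_1,m_2)$ with the factorizations $F_1=ab$ and $F_2=dd'$ in which $a,d>0$ and $(b,d)=1$. We have $m_1=ad$ and $m_2=bd'$. The condition $(b,d)=1$ is equivalent to $(b,d,R)=1$. We also put
\[
\bxi(\z)=\frac{(\log s_1,\log s_2,\log r,\log a,\log d)}{\log B}.
\]

Let $\gamma,\delta>0$ be small. Let $\mathcal{K}_\gamma$ be the set of $\nu\in[-1/\gamma,1/\gamma]$ at distance at least $\gamma$ from the real roots of $f$. Let $\mathcal{C}_\delta\subset\R^5$ be defined by
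\[
\xi_1,\xi_2,\xi_3\geq\delta,\qquad\delta\upsilon\leq\xi_4\leq(\tfrac12-\delta)\upsilon,\qquad\delta\upsilon\leq\xi_5\leq(2-\delta)\upsilon,
\]
and let $\mathcal{C}$ be the open cone $\bigcup_{\delta>0}\mathcal{C}_\delta$. We write $N(B;\gamma,\delta)$ for the sum of $n(\z)$ over the $\z$ with $v/u\in\mathcal{K}_\gamma$ and $\bxi(\z)\in\mathcal{C}_\delta$.

\begin{lemma}\label{restrict}
If $B$ is large in terms of $\gamma$ and $\delta$, then
\[
N_{U,H}(B)=4N(B;\gamma,\delta)+\big(O(\gamma^{1/2})+O_\gamma(\delta)\big)B(\log B)^5.
\]
\end{lemma}

\begin{proof}
We use Lemma \ref{param} and the upper bound of Lemma \ref{tsum}. We first treat $v/u\notin\mathcal{K}_\gamma$, by bounding $\sum_v\mathcal{A}(v/u)\tau(F_1)\tau(F_2)$ with \eqref{area} and \eqref{E1}. The range $|v/u|\asymp2^j\gg1/\gamma$ contributes $O(2^{-j/2}u(\log B)^2)$. The range where $v/u$ is at distance $\asymp2^{-j}$ from a root, with $u^{-1/2}\leq2^{-j}\ll\gamma$, contributes $O(j2^{-j}u(\log B)^2)$. There remain $O(u^{1/2})$ values of $v$, and each contributes $O(u^\eps)$ because $|f(v/u)|\geq u^{-3}$. Multiplying by $B/(s_1s_2ru)$ and summing over $j$ and $\s$, we get $O(\gamma^{1/2}B(\log B)^5+B)$.

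Now let $v/u\in\mathcal{K}_\gamma$, and let implied constants depend on $\gamma$. Then $|F_1|\asymp u$ and $|F_2|\asymp u^2$. Put $a^*=(m_2,F_1)$. Comparing valuations shows that $|F_1|\leq aa^*\leq R|F_1|$. Exchanging $(s_1,m_1)$ and $(s_2,|m_2|)$, while keeping the sign of $m_2$, preserves $n(\z)$ and exchanges $a$ and $a^*$. For large $B$, the tuples counted by $N(B;\gamma,\delta)$ have $a<a^*$.

It is therefore enough to bound the contribution of the tuples with $a\leq a^*$ and $\bxi(\z)\notin\mathcal{C}_\delta$. These satisfy $a\ll u^{1/2}$. We apply Lemma \ref{erdos} with $N$ a large multiple of $u$. If $\min(s_1,s_2,r)<B^\delta$, we use \eqref{E1}. If $a<u^\delta$ or $u^{1/2-\delta}<a\ll u^{1/2}$, we use \eqref{E2}. If $d<u^\delta$ or $|d'|\ll u^\delta$, we use \eqref{E3}. Each case contributes $O(B(\log B)^4(1+\delta\log B))$.
\end{proof}

\subsection{Setting up}

Fix a smooth function $\psi\geq0$ on $\R$, with compact support avoiding the roots of $f$. Fix also a smooth $w\geq0$ supported in $[\frac12,2]$, such that $\sum_{j\in\Z}w(x/2^j)=1$ for $x>0$. Then $\int w(x)\,\D x/x=\log2$. If $s_1s_2$ is squarefree, put
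\[
\Sigma(\s;A,Y)=\sum_{(v,u)=1}\psi\Big(\frac vu\Big)\sum_{\substack{ab=F_1,\ dd'=F_2\\(b,d,R)=1}}\vartheta(s_1ad,s_2bd')\,w\Big(\frac aA\Big)w\Big(\frac d{uY}\Big),
\]
and otherwise put $\Sigma(\s;A,Y)=0$.

We let $\s$ run over the set $\mathcal{B}$ of integer points of a box $\prod_{i=1}^3(S_i,2S_i]$, where the $S_i\geq1$ are powers of $2$. We put $X=S_1S_2S_3^2$. Then $X<u\leq16X$ and
\begin{equation}\label{dense}
\#\mathcal{B}=S_1S_2S_3\geq X^{1/2}.
\end{equation}
We assume that, for some fixed $\delta>0$,
\begin{equation}\label{ranges}
X^\delta\leq A\leq X^{1/2-\delta},\qquad Y^*\leq X^{1-\delta}.
\end{equation}
The error to be estimated is
\[
\mathcal{E}(\s;A,Y)=\Sigma(\s;A,Y)-(\log2)^2\,\mathfrak{S}_\vartheta(\s)\,u\int_\R\psi.
\]

Let $1\leq Z\leq X^{1/6}$ be a parameter. We write $\vartheta=\sum_k\beta_k$, where $\beta_k=\mu(k)^2\prod_{p\mid k}(\vartheta_p-1)$. The function $\beta_k$ is bounded by $1$ and depends only on its arguments modulo $k$. We have $|\beta_p(n_1,n_2)|\leq p^{-2}$ if $p\nmid n_1n_2$, and $|\beta_p|\leq2/p$ always. Hence
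\begin{equation}\label{tail}
\sum_{k>Z}|\beta_k(n_1,n_2)|\leq Z^{-1/2}\prod_p\big(1+p^{1/2}|\beta_p(n_1,n_2)|\big)\ll Z^{-1/2}|n_1n_2|^\eps.
\end{equation}

We begin with the range where one of $d$ and $d'$ is small.

\begin{lemma}\label{easy}
Assume \eqref{ranges} and $Y^*\geq AZ^3$. For every $\s\in\mathcal{B}$,
\[
\mathcal{E}(\s;A,Y)\ll X^{1+\eps}\big(Z^{-1/2}+X^{-\delta/4}\big).
\]
\end{lemma}

\begin{proof}
We may assume that $s_1s_2$ is squarefree. Suppose first that $Y\leq1$, so that $ad\ll X/Z^3$. We truncate $\vartheta$ at $k\leq Z$ using \eqref{tail}, and we fix $a$, $d$ and $k$, with $(ad,u)=1$. Apart from the condition $(v,u)=1$, the arithmetic part of the summand is periodic in $v$ modulo $Radk$, and is supported on $O(k\varrho(d))$ classes. On each class we detect $(v,u)=1$ by M\"obius inversion and replace the sum by an integral, with error $O(\tau(u))$. These errors add up to $O(X^{1+\eps}/Z)$.

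Let $\mathfrak{d}(a,d)$ be the integral of $\vartheta(s_1ad,s_2bd')$ over the $v\in\widehat\Z$ with $(u,v)=1$, $a\mid F_1$, $d\mid F_2$ and $(b,d)=1$. For $p\nmid adu$, the mean of $|\beta_p|$ over $v\in\Z_p$ is $O(p^{-2})$. So the first inequality in \eqref{tail} allows us to complete the sum over $k$, at a cost of $O(X^\eps Z^{-1/2}/(ad))$ in the density. Thus
\[
\Sigma(\s;A,Y)=u\bigg(\int_\R\psi\bigg)\sum_{a,d}\mathfrak{d}(a,d)\,w\Big(\frac aA\Big)w\Big(\frac d{uY}\Big)+O(X^{1+\eps}Z^{-1/2}).
\]

We have $\mathfrak{d}(a,d)=\prod_p\mathfrak{d}_p(\ord_pa,\ord_pd)$, where $\mathfrak{d}_p(i,j)\ll p^{-i-j}$ and $\sum_{i,j}\mathfrak{d}_p(i,j)=\sigma_p(\s)$. For $p\nmid u$, the values $\mathfrak{d}_p(0,0)$, $\mathfrak{d}_p(1,0)$ and $\mathfrak{d}_p(0,1)$ are $1$, $1/p$ and $(1+\eta(p))/p$, up to $O(p^{-2})$. It follows that
\[
\sum_{a,d}\frac{\mathfrak{d}(a,d)}{a^{z_1}d^{z_2}}=\zeta(1+z_1)\zeta_E(1+z_2)\mathcal{G}(z_1,z_2),
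\]
where $\mathcal{G}$ is holomorphic and $O(u^\eps)$ for $\Re z_i\geq-1/4$, and $L(1,\eta)\mathcal{G}(0,0)=\mathfrak{S}_\vartheta(\s)$. By Mellin inversion, the weighted sum over $a$ and $d$ equals
\[
(\log2)^2\mathfrak{S}_\vartheta(\s)+O\big(X^\eps(A^{-1/4}+(uY)^{-1/4})\big).
\]
This proves the lemma for $Y\leq1$.

If $Y>1$, we fix $a$ and $|d'|$ instead, so that $a|d'|\ll X/Z^3$. With $\nu=v/u$, the smooth weight becomes $\psi(\nu)w(u|\nu^2-\Delta|/(Y|d'|))$, whose variation is $O(1)$. The local densities satisfy the same estimates and have the same sum $\sigma_p(\s)$. We apply Mellin inversion for each $\nu$ and reach the same conclusion.
\end{proof}

\subsection{Application of Lemma \ref{key}}

We now remove the restriction on $Y$, on average over $\s$.

\begin{lemma}\label{average}
There is $\delta'>0$, depending only on $\delta$, such that under \eqref{ranges},
\[
\sum_{\s\in\mathcal{B}}|\mathcal{E}(\s;A,Y)|\ll_\delta X^{1-\delta'}\#\mathcal{B}.
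\]
\end{lemma}

\begin{proof}
We shall show that for $Y^*\leq AZ^3$,
\begin{equation}\label{transfer}
\sum_{\s\in\mathcal{B}}|\Sigma(\s;A,Y)-\Sigma(\s;A,1)|\ll X^{1+\eps}\big(Z^{-1/2}+Z^CX^{-\delta/2}\big)\#\mathcal{B}.
\end{equation}
Applying this twice, we may replace any such $Y$ by $(AZ^3)^{-1}$, to which Lemma \ref{easy} applies. The lemma then follows on taking $Z=X^{\delta/(8C)}$.

We make four truncations. Each costs $O(X^{1+\eps}Z^{-1/2}\#\mathcal{B})$, by the divisor bound. First, we discard the $\s$ for which the squarefull part of $s_1s_2r$ exceeds $Z$. Second, we discard the $a$ whose squarefull part exceeds $Z$. Third, keeping the condition $(a,u)=1$, we replace the condition $(u,v)=1$ by $\sum_{e\mid(u,v)}\mu(e)$ and discard the $e>Z$. Fourth, we replace $\vartheta$ by $\sum_{k\leq Z}\beta_k$.

Fix $a$, $e$ and $k$. Write $a=a_0a'$, where $a'$ is the product of the primes which divide $a$ exactly once and do not divide $2\Delta Rek$. Then $a_0\ll Z^3$, and $q_0=2|\Delta|Reka_0\ll Z^5$ is coprime to $a'$. For the remaining $\s$ we have $(u,q_0^\infty)\leq(q_0Z)^2$, since $u\mid(s_1s_2r)^2$. So $q=q_0\,(u,q_0^\infty)$ satisfies $q\ll Z^C$ and $(u,q^\infty)\mid q$.

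We group the $\s$ with $e\mid u$ and $(a,u)=1$ according to the values of $q$, $(s_1,k)$ and $(s_2,k)$. There are $O(Z^C)$ groups. When $a\mid F_1$, the relation $a'b=F_1/a_0$ shows that $b$ modulo $Rk$ is determined by $F_1$ modulo $q_0$. So within each group, and for $a'\mid F_1$, the weight
\[
\mathbf{1}_{e\mid v}\,\mathbf{1}_{a_0\mid F_1}\,\mathbf{1}_{(b,d,R)=1}\,\beta_k(s_1ad,s_2bd')
\]
is given by one function $\kappa(u,v,d,d')$ modulo $q$.

The sum over $v$, $d$ and $d'$ is now $S(u,Y)$, with modulus $a'$ and $W(M)=\psi(M_{11})w(-M_{12})$. This $W$ has compact support on $\mathcal{Q}(\R)$. Each $u$ arises from $O(X^\eps)$ triples $\s$. We apply Lemma \ref{key} with $16X$ in place of $X$, noting that $a'\gg A/Z^3$. Summing over the groups and over $e$, $k$ and $a$, we get a total
\[
\ll Z^CX^\eps\big(X(A\,\#\mathcal{B})^{1/2}+AX^{1/2}\#\mathcal{B}\big).
\]
By \eqref{dense} and \eqref{ranges}, this is $O(Z^CX^{1-\delta/2+\eps}\#\mathcal{B})$, which proves \eqref{transfer}.
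\end{proof}

\subsection{Summation over $s_1$, $s_2$ and $r$}

\begin{lemma}\label{equi}
Let $\psi\geq0$ and $\Psi\geq0$ be Riemann integrable, with compact supports contained in $\{\nu\in\R:f(\nu)\neq0\}$ and in $\mathcal{C}$ respectively. For $\vartheta\in\{\theta,1\}$,
\[
\sum_{\z\in\mathcal{Z}}\frac{\vartheta(s_1m_1,s_2m_2)}{s_1s_2ru}\,\psi\Big(\frac vu\Big)\Psi(\bxi(\z))=\Big(\mathfrak{S}_\vartheta\int\psi\int\Psi+o(1)\Big)(\log B)^5.
\]
\end{lemma}

\begin{proof}
By positivity, we may assume that $\psi$ and $\Psi$ are smooth. We split $\s$ into dyadic boxes and insert the partitions of unity $\sum_Aw(a/A)$ and $\sum_Yw(d/(uY))$, where $A$ and $Y$ run over powers of $2$. There are $O((\log B)^5)$ pieces meeting the support of $\Psi$. For large $B$, they satisfy \eqref{ranges} and $X\geq B^\delta$, with some $\delta>0$ depending on $\Psi$.

On each piece, replacing $(a,d)$ by $(A,uY)$ in the argument of $\Psi$ changes its value by $o(1)$. We then apply Lemma \ref{average}. The sum of the main terms over $A$ and $Y$ is a Riemann sum of mesh $\log2/\log B$. So the left-hand side equals
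\[
(\log B)^2\bigg(\int\psi\bigg)\sum_{\s}\frac{\mathfrak{S}_\vartheta(\s)}{s_1s_2r}\bigg(\iint\Psi\Big(\frac{\log s_1}{\log B},\frac{\log s_2}{\log B},\frac{\log r}{\log B},\xi_4,\xi_5\Big)\D\xi_4\,\D\xi_5+o(1)\bigg)+o(1),
\]
where $s_1,s_2,r\leq B^{O(1)}$.

Write $\mathfrak{S}_\vartheta(\s)=\sum_{n_1\mid s_1,\,n_2\mid s_2,\,n_3\mid r}\mathfrak{h}(n_1,n_2,n_3)$. By \eqref{sigma}, the Euler factors of $\sum|\mathfrak{h}(n_1,n_2,n_3)|/(n_1n_2n_3)$ are $1+O(p^{-2})$. So this series converges, and without absolute values its sum is $\mathfrak{S}_\vartheta$. For fixed $n_1$, $n_2$, $n_3$ we compare the sum over $\s$ with an integral, and we conclude by dominated convergence.
\end{proof}

\subsection{Conclusion}

Fix $\gamma$ and $\delta$, and let $\delta_1>0$. For the tuples counted by $N(B;\gamma,\delta)$ we have $J_i^2\asymp_\gamma B^{1-\ell_i}$, where $\ell_i$ is evaluated at $\bxi(\z)$. Also $J_1J_2\asymp_\gamma B\mathcal{A}(v/u)/(s_1s_2ru)$. For large $B$, Lemma \ref{tsum} therefore shows that $n(\z)=0$ if $\max(\ell_1,\ell_2)>1+\delta_1$, and that
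\[
n(\z)=\big(\theta(s_1m_1,s_2m_2)+o(1)\big)\frac{B\mathcal{A}(v/u)}{s_1s_2ru}
\]
if $\max(\ell_1,\ell_2)\leq1-\delta_1$. In between, we use the upper bound of the same lemma. We apply Lemma \ref{equi} with $\vartheta=\theta$ to the main term, and with $\vartheta=1$ to the term $o(1)$ and to the intermediate range. Letting $\delta_1\to0$, we obtain
\[
\lim_{B\to\infty}\frac{N(B;\gamma,\delta)}{B(\log B)^5}=\mathfrak{S}_\theta\vol(\mathcal{P}\cap\mathcal{C}_\delta)\int_{\mathcal{K}_\gamma}\mathcal{A}(\nu)\,\D\nu.
\]
The involution $\bxi\mapsto(\xi_2,\xi_1,\xi_3,\upsilon-\xi_4,2\upsilon-\xi_5)$ preserves $\mathcal{P}$, so $\vol(\mathcal{P}\cap\mathcal{C})=\frac12\vol(\mathcal{P})$. In Lemma \ref{restrict} we now let $B\to\infty$, then $\delta\to0$, and finally $\gamma\to0$. This gives
\[
\lim_{B\to\infty}\frac{N_{U,H}(B)}{B(\log B)^5}=2\vol(\mathcal{P})\,\mathfrak{S}_\theta\int_\R\mathcal{A}(\nu)\,\D\nu.
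\]
Each factor on the right is positive, and by Lemma \ref{constant} the product is $c_{V,H}$. Theorem \ref{main} is proved.

\end{document}
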